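\documentclass[12pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fg}{\mathfrak g}
\newcommand{\U}{\mathrm U}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\Rc}{\check R}
\newcommand{\Pj}{\mathsf P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bs}{\mathbf s}
\newcommand{\bn}{\mathbf n}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
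\newcommand{\Tan}{\mathrm{Tan}}
\newcommand{\Web}{\mathrm{Web}}
\newcommand{\Ev}{\mathrm{Ev}}

\begin{document}

\title[Fundamental theorems for quantum groups]{Higher-order Casimir elements and the fundamental theorems of invariant theory for quantum groups of all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be any nontrivial finite-dimensional simple module of a Drinfeld--Jimbo quantum group of any finite type, with $q$ not a root of unity. We prove first and second fundamental theorems of invariant theory for $V$. The first says that the $R$-matrix and the quantum trace, from which the higher-order Casimir elements are built, produce all invariants: tangles coloured by $V$ span the endomorphisms of $V^{\otimes r}$ that commute with the quantum group and with the diagram automorphisms fixing $V$. The second says that all linear relations among these tangles follow from finitely many. In particular, the Reshetikhin--Turaev link polynomial of every simple module is characterised by finitely many skein relations. We also obtain, uniformly in all types, a finite presentation of the category of fundamental modules.
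\end{abstract}

\maketitle

\section{Introduction}

\subsection{Brief history}
Let $\U=\U_q(\fg)$ be the quantum group of a simple Lie algebra $\fg$. From the $R$-matrix and the quantum trace of one module $V$, Zhang, Gould and Bracken \cite{ZGB91} constructed a link polynomial $J_V$ (see also \cite{RT90}) and a sequence of central elements $C_{V,\ell}$, the higher-order quantum Casimir elements. For the natural module, these elements generate the centre in types $\mathsf A$ and $\mathsf C$ \cite{Bau98,Li10,DZ25}. In types $\mathsf B$ and $\mathsf D$, Dai and Zhang \cite{DZ25} complete them to a generating set by means of the spin modules. The question of generation for other modules is raised in \cite[\S4.3]{Dai22}.

The elements $C_{V,\ell}$ are the values of particular tangles. Behind that question therefore lie two general problems. Which invariants of $\U$ can be built from the $R$-matrix and the quantum trace of $V$? What are the relations among them? Answers are known as the first and the second fundamental theorem for $V$.

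The first problem has been studied one family of modules at a time. For natural modules it leads to Hecke and Birman--Murakami--Wenzl algebras, beginning with Jimbo \cite{Jim86}. Lehrer and Zhang \cite{LZ06} treated the strongly multiplicity free modules, which include the simple $\mathfrak{sl}_2$-modules and the $7$-dimensional module of $\mathsf G_2$; see also \cite{Mor11}. Wenzl treated minuscule modules of type $\mathsf E$ and spin modules \cite{Wen03,Wen12}. In all these cases $V\otimes V$ is multiplicity free.

Less is known about the second problem. For natural modules, $J_V$ is determined by the HOMFLYPT or Kauffman skein relations \cite{Tur88}. For a general module, the minimal polynomial of the $R$-matrix gives a skein relation, but there is no reason for it to evaluate every link. A closely related problem is that of Kuperberg \cite{Kup96}, to present the category of fundamental modules by generators and relations. He solved it in rank two. Presentations were later found in type $\mathsf A$ \cite{CKM14}, in type $\mathsf C$ \cite{BERT21} and for orthogonal groups \cite{BW23}. Relations for other exceptional types are given in \cite{SW24,MST24}, where their completeness is left open. We know of no earlier proof that a finite presentation exists in every type.

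In this paper we solve both problems for all $\fg$, all simple $V$, and all $q$ that are not roots of unity.

\subsection{Main results and approach}
Let $V$ be a nontrivial simple module, and let $\Sigma$ be the group of Dynkin diagram automorphisms fixing its highest weight. Our main result is Theorem~\ref{thm:main}, which has two parts.
\begin{enumerate}
\item \emph{For every $r$, tangles coloured by $V$ span $\End_\U(V^{\otimes r})^\Sigma$.}
\item \emph{The linear relations among such tangles form a finitely generated tensor ideal.}
\end{enumerate}
Thus $J_V$ is the only link invariant, up to a scalar, that satisfies a certain finite list of skein relations (Corollary~\ref{cor:skein}). This applies for instance to every coloured Jones polynomial and to every simple module of $\mathsf E_8$. Part (1) is a quantum phenomenon, since at $q=1$ oriented tangles give only the invariants of $\mathrm{GL}(V)$. As applications, we determine the central elements that can be built from $V$, show that links span the $\Sigma$-invariant part of the skein module of any connected oriented $3$-manifold, and give a criterion for $J_V$ to detect mutation.

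To prove (1) we add an auxiliary strand carrying a simple module of generic highest weight. Its presence reduces the symmetry from $\U$ to the Cartan subalgebra, where the statement becomes elementary. The higher-order Casimir elements then allow us to cut this module out of a bundle of $V$-strands, and so to remove the strand again by a quantum trace. The limit taken in this argument is modelled on the asymptotics of the dynamical twist \cite{ABRR98,EV99}. For an indeterminate $q$, one could instead approach (1) by expanding at $q=1$ and using a Tannakian result such as \cite{Sch08}. Our proof uses no deformation and works at each admissible value of $q$.

To prove (2) we first present the category of modules by webs (Theorem~\ref{thm:web}). For the fundamental modules, the relations are indexed by pairs and triples of fundamental weights. The proof combines Kostant's use of the Casimir element to isolate a Cartan component with the usual induction by crossing changes. The resulting normal form is in the spirit of Bergman's diamond lemma \cite{Ber78} and Elias's light ladders \cite{Eli15}. We pass from webs to tangles by (1) and the de-equivariantisation of Brugui\`eres and M\"uger \cite{Bru00,Mug00}.

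Section~\ref{sec:prelim} fixes conventions. Section~\ref{sec:eig} studies the eigenvalues of the Casimir elements, and Section~\ref{sec:aux} the auxiliary strand. Section~\ref{sec:web} gives the presentation by webs. The main theorem is stated and proved in Section~\ref{sec:main}.

\subsection{Notation}
We write $Q$ and $P$ for the root and weight lattices, $Q^+$ for the monoid generated by the simple roots $\alpha_i$, $P^+$ for the dominant weights, and $\rho$ for the half sum of the positive roots. Short roots have $(\alpha,\alpha)=2$, and $m_o$ is a positive integer with $m_o(P,P)\subseteq\Z$. Throughout, $\K$ is a field of characteristic $0$, the element $\hat q\in\K^\times$ is not a root of unity, and $q=\hat q^{\,m_o}$. We put
\[
c(\mu)=(\mu,\mu+2\rho),\qquad D(\xi)=\prod_{\alpha>0}\big(q^{(\xi,\alpha)}-q^{-(\xi,\alpha)}\big).
\]

\section{Preliminaries}\label{sec:prelim}

\subsection{The Drinfeld--Jimbo quantum group}
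The algebra $\U$ has generators $E_i,F_i$ and $K_\mu$ $(\mu\in P)$, with
\[
\Delta(E_i)=K_{\alpha_i}\otimes E_i+E_i\otimes1,\qquad \Delta(F_i)=F_i\otimes K_{\alpha_i}^{-1}+1\otimes F_i.
\]
Its triangular parts are $\U^-,\U^0,\U^+$. Let $\cD$ be the category of finite-dimensional modules of type $1$. We use the following standard facts \cite{APW91,Jan96,Tur94}.

The category $\cD$ is semisimple. Its simple objects $L(\mu)$, $\mu\in P^+$, are absolutely simple and have the classical characters. For $X\in\cD$, let $\Pi(X)$ be the set of weights and $\Pj_\eta$ the projection onto the weight space $X_\eta$. Every constituent of $X\otimes L(\mu)$ has the form $L(\mu+\eta)$ with $\eta\in\Pi(X)$, and has multiplicity at most $\dim X_\eta$. Equality holds for all $\eta$ if $\mu+\Pi(X)\subseteq P^+$. In that case we call $\mu$ \emph{deep} for $X$.

The category $\cD$ is a ribbon category. Its braiding is
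\begin{equation}\label{eq:R}
\Rc_{X,Y}=\mathrm{flip}\circ\mathcal K\circ\sum_{\beta\in Q^+}\mathfrak R_\beta,\qquad \mathfrak R_\beta\in\U^-_{-\beta}\otimes\U^+_\beta .
\end{equation}
Here $\mathcal K$ acts on $X_\eta\otimes Y_{\eta'}$ by $q^{(\eta,\eta')}$, we have $\mathfrak R_0=1\otimes1$, and $\mathfrak R_{\alpha_i}$ is a nonzero multiple of $F_i\otimes E_i$. The twist $\theta$ acts on $L(\mu)$ by $q^{c(\mu)}$, and
$\theta_{X\otimes Y}=\Rc_{Y,X}\Rc_{X,Y}(\theta_X\otimes\theta_Y)$.
The duality maps differ from those of vector spaces at most by $K_{\pm2\rho}$. The quantum dimension of $L(\mu)$ is $d_\mu=D(\mu+\rho)/D(\rho)\neq0$.

\subsection{Tangle operators}
Fix $0\neq\lambda\in P^+$ and put $V=L(\lambda)$. A \emph{word} is a tensor product of copies of $V$ and $V^*$. Its \emph{degree} is the number of factors $V$ minus the number of factors $V^*$.

Let $\Tan$ be the monoidal category whose objects are the words and whose morphisms are $\K$-linear combinations of isotopy classes of framed oriented tangles, closed components being allowed. It is generated by finitely many crossings, cups and caps. There are no tangles between words of different degrees. Colouring every strand by $V$ defines the Reshetikhin--Turaev functor \cite{RT90}
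\[
\cF:\Tan\longrightarrow\cD .
\]
Its value on a link is the link polynomial $J_V$. We call the morphisms in the image of $\cF$ \emph{tangle operators}. They include the braidings and twists of words, and they are closed under linear combinations, composition, tensor product and partial quantum traces.

Let $\Sigma$ be the group of diagram automorphisms fixing $\lambda$. Each $\sigma\in\Sigma$ acts on $\U$ as a Hopf automorphism fixing $K_{2\rho}$ and $\sum\mathfrak R_\beta$. It acts on $V$ by the unique linear map that fixes a highest weight vector and satisfies $\sigma(uv)=\sigma(u)\sigma(v)$. Every word is thereby a module over $\U\rtimes\Sigma$, and tangle operators commute with $\Sigma$.

\begin{lemma}\label{lem:occur}
If $\mu\in P^+\cap(d\lambda+Q)$, then $L(\mu)$ is a summand of a word of degree $d$.
\end{lemma}

\begin{proof}
The classical limit of $V\otimes V^*$ is a faithful self-dual representation of the adjoint group. Hence every $L(\kappa)$ with $\kappa\in Q$ occurs in a tensor power of $V\otimes V^*$. If $X$ is any word of degree $d$, it follows that $\Hom_\U(L(\mu)\otimes X^*,Y)\neq0$ for some such power $Y$. Then $L(\mu)$ occurs in $Y\otimes X$.
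\end{proof}

\subsection{Higher-order quantum Casimir elements}
For $X\in\cD$ there is an element $\Gamma_X\in\End(X)\otimes\U$ that acts on every $X\otimes M$ as $\Rc_{M,X}\Rc_{X,M}$. The central elements of \cite{ZGB91} are
\[
C_{V,\ell}=\Tr_1\Big((K_{2\rho}\otimes1)\Big(\frac{\Gamma_V-1}{q-q^{-1}}\Big)^{\ell}\Big),\qquad\ell\geq0 .
\]
It is convenient to use instead
\[
T_{X,M}=\theta_{X\otimes M}(1\otimes\theta_M^{-1})=\Gamma_X(\theta_X\otimes1),\qquad
Z_\ell=q^{\ell c(\lambda)}\Tr_1\big((K_{2\rho}\otimes1)\Gamma_V^{\ell}\big).
\]
The $Z_\ell$ and the $C_{V,\ell}$ have the same linear span. On a module $M$, the element $Z_\ell$ acts as the partial quantum trace of $T_{V,M}^\ell$ over $V$. In particular it acts on every word as a tangle operator.

\section{Eigenvalues of higher-order quantum Casimir elements}\label{sec:eig}

Put $\xi=\mu+\rho$. On the summand $L(\mu+\eta)$ of $X\otimes L(\mu)$, the operator $T_{X,L(\mu)}$ acts by $q$ raised to the power
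\begin{equation}\label{eq:T}
c(\mu+\eta)-c(\mu)=2(\xi,\eta)+(\eta,\eta)=2(\mu,\eta)+c(\eta).
\end{equation}
Taking quantum traces gives the well-known eigenvalue of $Z_\ell$ on $L(\mu)$ (cf.\ \cite{GZB91}):
\begin{equation}\label{eq:eig}
\omega_\mu(Z_\ell)=\sum_{\eta\in\Pi(V)}[V\otimes L(\mu):L(\mu+\eta)]\,\frac{D(\xi+\eta)}{D(\xi)}\,q^{\ell(2(\xi,\eta)+(\eta,\eta))}.
\end{equation}

Consider the finite sums $\mu\mapsto\sum_{\beta\in P}p_\beta(\mu)q^{(\mu,\beta)}$, where the $p_\beta$ are polynomials over $\K$. The functions $n\mapsto n^ka^n$ on $\mathbb N$ are linearly independent, and $q$ is not a root of unity. Hence these sums form an integral domain $\mathcal R$, and no nonzero element of $\mathcal R$ vanishes on all of $Q\cap P^+$.

We say that a statement holds for \emph{generic} $\mu$ if there is $0\neq r\in\mathcal R$ such that it holds for all $\mu\in Q\cap P^+$ with $r(\mu)\neq0$. Finitely many such statements can be satisfied simultaneously. A generic $\mu$ is deep for any given module.

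\begin{proposition}\label{prop:sep}
The following holds for generic $\mu$. If $\mu'\in P^+$ satisfies $c(\mu')=c(\mu)$ and $\omega_{\mu'}(Z_\ell)=\omega_\mu(Z_\ell)$ for all $\ell\geq0$, then $\mu'\in\Sigma\mu$.
\end{proposition}

\begin{proof}
Put $\xi'=\mu'+\rho$. For generic $\mu$, the sum \eqref{eq:eig} consists of $|\Pi(V)|$ geometric sequences in $\ell$, with distinct ratios and nonzero coefficients. The sum for $\mu'$ has at most that many terms. Since geometric sequences with distinct ratios are linearly independent, there are a permutation $g$ of $\Pi(V)$ and integers $1\leq n_\eta\leq\dim V$ such that, for all $\eta\in\Pi(V)$,
\begin{align}
2(\xi,\eta)+(\eta,\eta)&=2(\xi',g\eta)+(g\eta,g\eta),\label{eq:s1}\\
\dim V_\eta\cdot D(\xi+\eta)D(\xi')&=n_\eta\, D(\xi'+g\eta)D(\xi).\label{eq:s2}
\end{align}
There are finitely many choices of $g$ and $(n_\eta)$, so we may fix one.

The weights of $V$ span $P\otimes\mathbb Q$, so \eqref{eq:s1} has at most one solution $\xi'$ for each $\xi$. Either solvability confines $\xi$ to a proper affine subspace, which we exclude, or $\xi'=A\xi+b$ for a fixed affine map. The condition $c(\mu')=c(\mu)$ says that $|A\xi+b|^2=|\xi|^2$. Unless this holds identically, we exclude its solutions. If it does, then $b=0$ and $A$ is orthogonal, and \eqref{eq:s1} gives $g\eta=A\eta$. Thus $A$ preserves $\Pi(V)$. It also preserves $Q$, which is generated by the differences of weights of $V$.

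Both sides of \eqref{eq:s2} are now elements of $\mathcal R$. As before, we may assume that they agree for all $\xi\in P$ and all $\eta$. Given a root $\alpha$, choose $\eta\in\Pi(V)$ with $(\eta,\alpha)\neq0$. On the lattice $P\cap\alpha^\perp$ the right side of \eqref{eq:s2} vanishes, whereas $D(\xi+\eta)$ vanishes only on finitely many proper affine subspaces. Hence $D(A\xi)$ vanishes on the rest of this lattice, which forces $A\alpha^\perp$ to be a root hyperplane.

So $A$ permutes the Weyl chambers. As $\xi$ and $\xi'=A\xi$ both lie in the open dominant chamber, $A$ preserves that chamber and permutes its walls. The simple roots are primitive in $Q$, so $A$ permutes them and is a diagram automorphism. It preserves $\Pi(V)$, hence fixes $\lambda$. Therefore $A\in\Sigma$ and $\mu'=A\mu$.
\end{proof}

\begin{corollary}\label{cor:proj}
For generic $\mu$ and any word $Y$, the projection of $Y$ onto the sum of its isotypic components of types $L(\sigma\mu)$, $\sigma\in\Sigma$, is a tangle operator.
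\end{corollary}

\begin{proof}
The tangle operators $\theta_Y$ and $Z_\ell$ are scalar on each isotypic component, and they commute with $\Sigma$. By Proposition~\ref{prop:sep}, the projection is a polynomial in them.
\end{proof}

\section{Tangles with an auxiliary strand}\label{sec:aux}

\subsection{Weight projections}
We begin with the counterpart of the first fundamental theorem for $\U^0$.

\begin{lemma}\label{lem:torus}
Let $X,X'$ be words of the same degree. Then $\Hom_{\U^0}(X,X')$ is spanned by composites of tangle operators and of operators $1_{X_1}\otimes\Pj_\eta$ on words $X_1\otimes X_2$, where $\Pj_\eta$ is a weight projection of $X_2$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the linear category spanned by these composites. A weight projection of one tensor factor of a word is a sum of products of the operators $1\otimes\Pj_\eta$, and conversely. So $\mathcal L$ is the monoidal category generated by the tangle operators and the weight projections of $V$ and $V^*$.

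Composing \eqref{eq:R} on both sides with weight projections, we find that $\mathcal L$ contains $\mathrm{flip}\circ\mathfrak R_\beta$ for each $\beta$, on any two factors. In particular it contains the flips, and the operators $F_i\otimes E_i$ on $V\otimes V$. It contains $K_{\pm2\rho}$, hence also the duality maps of the vector space $V$. Thus $\mathcal L$ is closed under permutations of factors and under ordinary contractions. We may therefore assume that $X=X'=V^{\otimes r}$.

Since $V$ is absolutely simple, $\End(V)$ is spanned by monomials in the letters $E_i$, $F_i$ and $\Pj_\eta$. So $\End_{\U^0}(V^{\otimes r})$ is spanned by tensor products $a_1\otimes\dots\otimes a_r$ of such monomials with total weight $0$. For each $i$, the letters $E_i$ and $F_i$ occur equally often in such a product, and we match them in pairs. It follows that the tensor product of all the individual letters lies in $\mathcal L$. The operator $a_1\otimes\dots\otimes a_r$ is obtained from it by permutations and contractions.
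\end{proof}

\subsection{Annular operators}
An \emph{annular operator} from a word $X$ to a word $X'$ is a family of maps $f_M:X\otimes M\to X'\otimes M$, $M\in\cD$, which is a linear combination of composites of families of two kinds:
\begin{enumerate}
\item[(a)] $\cF(\tau)\otimes1_M$, where $\tau$ is a tangle;
\item[(b)] $1_{X_1}\otimes T_{X_2,M}$, where $X_1,X_2$ are words.
\end{enumerate}
Such a family is natural in $M$, and $f_M$ is a tangle operator whenever $M$ is a word.

For $N\in\cD$ put $\overline N=N/\sum_iF_iN$. By semisimplicity, $\Hom_\U(N,N')=\Hom_{\U^0}(\overline N,\overline{N'})$. Let $m$ be a highest weight vector of $L(\mu)$. In $\overline{X\otimes L(\mu)}$ we have
\begin{equation}\label{eq:move}
[w\otimes F_im']=-q^{-(\alpha_i,\nu)}[F_iw\otimes m'],\qquad w\in X,\ m'\in L(\mu)_\nu .
\end{equation}
Hence $w\mapsto[w\otimes m]$ maps $X$ onto $\overline{X\otimes L(\mu)}$. For deep $\mu$ it is bijective, by comparison of dimensions. We obtain bijections
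\[
\pi_\mu:\Hom_\U(X\otimes L(\mu),X'\otimes L(\mu))\longrightarrow\Hom_{\U^0}(X,X')
\]
that respect composition and satisfy $\pi_\mu(\cF(\tau)\otimes1)=\cF(\tau)$.

\begin{lemma}\label{lem:B}
There is an operator $B$ on $X_1\otimes X_2$ such that
\[
\pi_\mu(1_{X_1}\otimes T_{X_2,L(\mu)})=B\circ(1\otimes K_{2\mu})
\]
for all sufficiently deep $\mu$. Its block $B_{\eta'\eta}$ from $X_1\otimes(X_2)_\eta$ to $X_1\otimes(X_2)_{\eta'}$ vanishes unless $\eta'\geq\eta$, and $B_{\eta\eta}$ is the scalar $q^{c(\eta)}$.
\end{lemma}

\begin{proof}
Write each $\mathfrak R_\beta$ as a sum of terms $F\otimes E$, with $F$ a monomial. For $v\in(X_2)_\eta$, formula \eqref{eq:R} gives
\[
\Gamma_{X_2}(v\otimes m)=\sum_\beta\sum_{F\otimes E}q^{(\mu,\eta)+(\mu-\beta,\eta+\beta)}\,Ev\otimes Fm .
\]
By \eqref{eq:move}, $[w\otimes Fm]=q^{-(\mu,\beta)}[F'w\otimes m]$, where $F'\in\U^-_{-\beta}$ does not depend on $\mu$. Therefore
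\[
\pi_\mu(1\otimes\Gamma_{X_2})(u\otimes v)=q^{2(\mu,\eta)}\sum_\beta\sum_{F\otimes E}q^{-(\beta,\eta+\beta)}\,\Delta(F')(u\otimes Ev).
\]
As $\theta_{X_2}$ preserves weights, this proves the existence of $B$.

The operator $\Delta(F')$ lowers the weight of the second factor by at most $\beta$, and the part that lowers it by exactly $\beta$ is $1\otimes F'$. So $B$ is triangular, and $B_{\eta\eta}=1\otimes b_\eta$ with $b_\eta$ independent of $X_1$. Taking $X_1$ trivial and using \eqref{eq:T}, we get $b_\eta=q^{c(\eta)}$.
\end{proof}

\begin{proposition}\label{prop:full}
Let $X,X'$ be words of the same degree. For generic $\mu$, every element of $\Hom_\U(X\otimes L(\mu),X'\otimes L(\mu))$ equals $f_{L(\mu)}$ for some annular operator $f$.
\end{proposition}

\begin{proof}
Let $t$ be a homomorphism from $P$ to the multiplicative group of an extension field of $\K$, acting on vectors of weight $\eta$ by $t(\eta)$. Given a composite $f$ of families (a) and (b), define $f(t)$ by replacing each factor (a) by $\cF(\tau)$ and each factor (b) by $B(1\otimes t)$. Then $f(t)$ is a weight-preserving map whose entries are Laurent polynomials in $t$. For deep $\mu$ we have $\pi_\mu(f_{L(\mu)})=f(t_\mu)$, where $t_\mu(\eta)=q^{2(\mu,\eta)}$.

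It suffices to find one $t$ for which the $f(t)$ span all weight-preserving maps. Indeed, some maximal minor formed from finitely many $f(t)$ is then a nonzero Laurent polynomial, and its value at $t_\mu$ is a nonzero element of $\mathcal R$.

Choose a basis of $\Hom_{\U^0}(X,X')$ consisting of composites as in Lemma~\ref{lem:torus}. Choose a homomorphism $h:P\to\Z$ which is positive on the simple roots, and injective on $\Pi(X_2)$ for each of the finitely many words $X_2$ involved. Over $\K(z)$, put $t(\eta)=z^{-h(\eta)}$.

By Lemma~\ref{lem:B}, the operator $B(1\otimes t)$ is diagonalisable, with distinct eigenvalues $q^{c(\eta)}t(\eta)$ indexed by $\eta\in\Pi(X_2)$. Each $w_\eta\in X_1\otimes(X_2)_\eta$ extends to an eigenvector $\sum_{\eta'\geq\eta}w_{\eta'}$, determined by
\[
\big(q^{c(\eta)}z^{h(\eta'-\eta)}-q^{c(\eta')}\big)\,w_{\eta'}=\sum_{\eta\leq\eta''<\eta'}z^{h(\eta'-\eta'')}B_{\eta'\eta''}w_{\eta''}\qquad(\eta'>\eta).
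\]
By induction, every $w_{\eta'}$ with $\eta'>\eta$ is regular at $z=0$ and vanishes there. Hence the spectral projections of $B(1\otimes t)$ are regular at $z=0$, with values $1\otimes\Pj_\eta$.

These spectral projections are polynomials in $B(1\otimes t)$ over $\K(z)$. Substituting them for the $1\otimes\Pj_\eta$ in our basis gives elements of the $\K(z)$-span of the $f(t)$ that specialise to a basis at $z=0$. They are therefore a basis.
\end{proof}

\section{A presentation by webs}\label{sec:web}

This section is independent of the previous two.

\subsection{Generators}
Let $\Lambda$ be a subgroup of $P\times\Z$ containing $Q\times0$. Let $\cD_\Lambda$ be the category of $\Z$-graded objects of $\cD$ whose pairs (weight, degree) lie in $\Lambda$, with degree-preserving morphisms and with the braiding and twist of $\cD$. For $\Lambda=P\times0$ this is $\cD$ itself.

The simple objects $L(\mu)$ are indexed by the monoid $\Lambda^+=\Lambda\cap(P^+\times\Z)$. Inner products and $c(\mu)$ ignore the degree, and $\kappa<\mu$ means that $0\neq\mu-\kappa\in Q^+\times0$. For $\kappa<\mu$ in $\Lambda^+$ we have $(\kappa,\rho)<(\mu,\rho)$ and $c(\kappa)<c(\mu)$.

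By Gordan's lemma, $\Lambda^+$ is generated by a finite set $\Omega$ of nonzero elements, which we fix. For $\Lambda=P\times0$ we take the fundamental weights. A \emph{list} is a finite sequence $\ba=(a_1,\dots,a_k)$ in $\Omega$. Its \emph{weight} is $|\ba|=\sum a_i$, and its \emph{content} is its class in $\mathbb N^\Omega$. The module $L(\ba)=L(a_1)\otimes\dots\otimes L(a_k)$ contains $L(|\ba|)$ once, as the \emph{Cartan component}. All its other constituents have smaller highest weight.

Order the contents first by $(|\ba|,\rho)$, then by length, and then lexicographically. This is a well-order $\prec$ compatible with addition. We compare lists through their contents. A list is \emph{standard} if its content is the least one of its weight, and we fix a standard list $\bs(\kappa)$ for each $\kappa\in\Lambda^+$. Sublists of standard lists are standard.

Call a list \emph{basic} if it has length two, or if it is not standard but all its proper sublists are. By Dickson's lemma there are finitely many basic lists. Let $\ba$ be basic and let $\bs(\kappa)\prec\ba$. Choose bases of $\Hom(L(\ba),L(\kappa))$ and $\Hom(L(\kappa),L(\ba))$, and identify $L(\kappa)$ with the Cartan component of $L(\bs(\kappa))$. This gives finitely many morphisms in all, the \emph{descending vertices} $d:\ba\to\bs(\kappa)$ and the \emph{ascending vertices} $u:\bs(\kappa)\to\ba$.

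Let $\mathrm{Fr}$ be the $\K$-linear strict braided monoidal category freely generated by the objects $\Omega$ and the vertices, and let $\Ev:\mathrm{Fr}\to\cD_\Lambda$ be the evaluation functor. We omit tensor factors that are identities. The morphisms of $\mathrm{Fr}$ are spanned by \emph{diagrams}
\[
\beta_kv_k\beta_{k-1}\cdots v_1\beta_0,
\]
where the $v_i$ are vertices and the $\beta_i$ are braids. The \emph{levels} of a diagram are the contents of $\beta_0,\dots,\beta_k$.

A diagram is \emph{descending} or \emph{ascending} if all its vertices are. A \emph{valley} is a descending diagram followed by an ascending one. No level of a valley exceeds both its source and its target. A braid diagram is \emph{layered}, with respect to a total order on its strands, if the earlier strand is on top at every crossing. As a braid, it is then determined by its permutation and the order.

\subsection{Relations}
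In $\mathrm{Fr}$, let $\theta_\ba$ be the full twist braid on $\ba$ multiplied by $\prod_iq^{c(a_i)}$. It evaluates to the twist of $L(\ba)$. Consider the following relations.
\begin{enumerate}
\item[(R1)] $\theta v=v\theta$ for every vertex $v$.
\item[(R2)] $\Rc_{a,b}=q^{2(a,b)}\Rc_{b,a}^{-1}+\sum ud$ and $\Rc_{a,a}=q^{(a,a)}1+\sum ud$, for $a,b\in\Omega$.
\item[(R3)] $1_\ba=\sum ud$ for every basic list $\ba$ that is not standard.
\end{enumerate}
Here $\sum ud$ denotes a linear combination of composites of a descending and an ascending vertex, chosen so that the relation holds in $\cD_\Lambda$. In (R2) the remaining terms agree on the Cartan component, so we can and do use only composites through lists of strictly smaller weight. Let $\Web_0$ be the quotient of $\mathrm{Fr}$ by (R1)--(R3). By (R1), $\theta$ commutes with all morphisms of $\Web_0$.

\begin{lemma}\label{lem:e}
For each list $\ba$ there is an idempotent $e_\ba\in\K[\theta_\ba]$ in $\Web_0$ that evaluates to the projection onto the Cartan component and has the following properties.
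\begin{enumerate}
\item If $|\bb|<|\ba|$, then $fe_\ba=0$ and $e_\ba g=0$ for all $f:\ba\to\bb$ and $g:\bb\to\ba$.
\item If $\beta,\beta':\ba\to\ba'$ are braids, then $\beta e_\ba=e_{\ba'}\beta$, and $\beta e_\ba$ is proportional to $\beta'e_\ba$.
\item The identity $1_\ba$ is a linear combination of morphisms $ge_\bs f$, where $\bs$ is standard, $f$ is a descending diagram and $g$ is an ascending diagram.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu=|\ba|$. Let $\mathcal J$ be the span of the diagrams $\beta_2ud\beta_1$ with source $\ba$ and with $ud$ as in (R2). They pass through lists of weight less than $\mu$.

Any two braids $\ba\to\ba'$ are proportional modulo $\mathcal J$. Indeed, (R2) lets us switch crossings, so up to a nonzero scalar the class of a braid depends only on its permutation. It also lets us remove a crossing of two adjacent equal entries. After sorting the list, such crossings generate all permutations that preserve it.

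In particular $\theta_\ba=q^{c(\mu)}+j$ with $j\in\mathcal J$, the scalar being read off on the Cartan component. We show by induction on $(\mu,\rho)$ that $\theta_\ba$ is annihilated by a polynomial whose roots are among the $q^{c(\kappa)}$, $\kappa\leq\mu$. By the inductive hypothesis and the naturality of $\theta$, we have $p(\theta_\ba)j=0$ for a polynomial $p$ with roots among the $q^{c(\kappa)}$, $\kappa<\mu$. Hence $p(\theta_\ba)(\theta_\ba-q^{c(\mu)})=0$, as required.

Since $q$ is not a root of unity, $p(q^{c(\mu)})\neq0$. So $e_\ba=p(\theta_\ba)/p(q^{c(\mu)})$ is the spectral idempotent of $\theta_\ba$ for the eigenvalue $q^{c(\mu)}$. The naturality of $\theta$ gives (1) and the first claim in (2). The second claim follows because $\mathcal Je_\ba=0$. Moreover $1-e_\ba$ is a multiple of $\theta_\ba-q^{c(\mu)}$ in $\K[\theta_\ba]$, so it lies in $\mathcal J$.

We prove (3) by induction on $\prec$. If $\ba$ is standard, write $1=e_\ba+(1-e_\ba)$. If it is not, move a basic non-standard sublist to the front by a braid and apply (R3). In both cases it remains to treat diagrams $\beta_2ud\beta_1$. There we insert the decomposition of the identity of the smaller list between $d$ and $u$.
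\end{proof}

\begin{corollary}\label{cor:valley}
The values of valleys span $\Hom(L(\ba),L(\ba'))$ for all lists $\ba,\ba'$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:e}(3), any morphism $\phi$ is a linear combination of terms $g'(e_{\bs'}f'\phi\,ge_\bs)f$. The bracket is a map between simple objects. It vanishes unless $|\bs|=|\bs'|$. In that case the standard lists $\bs$ and $\bs'$ have the same content, and the bracket is a multiple of $\beta e_\bs$ for a braid $\beta$. Finally, $e_\bs$ is a linear combination of braids.
\end{proof}

A \emph{peak} is a diagram $d\beta u$ with $u$ ascending and $d$ descending. A strand of $\beta$ is \emph{active} if it starts at $u$ or ends at $d$. An \emph{overlap} is a peak in which $\beta$ is layered, all strands are active, and at least one strand joins $u$ to $d$. There are finitely many overlaps in $\mathrm{Fr}$. By Corollary~\ref{cor:valley} we may impose one more family of relations.
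\begin{enumerate}
\item[(R4)] Each overlap equals a chosen linear combination of valleys having the same value in $\cD_\Lambda$.
\end{enumerate}
Let $\Web$ be the quotient of $\Web_0$ by (R4).

\subsection{Completeness of the relations}

\begin{lemma}\label{lem:peak}
The morphisms of $\Web$ are spanned by valleys.
\end{lemma}

\begin{proof}
We first claim that a peak $d\beta u$, with $\beta$ of content $\bn$, is a linear combination of diagrams all of whose levels are $\prec\bn$. We use induction on the number of crossings in a diagram of $\beta$.

By (R2), switching a crossing changes the peak by a nonzero scalar and by terms $(d\beta_2u')(d'\beta_1u)$. Both factors of such a term are peaks of the same content with fewer crossings. So we may assume that $\beta$ is layered, for any order of the strands we like.

Suppose that some strand joins $u$ to $d$. Put the active strands before the others. Then $\beta=s'^{-1}(\beta_1\otimes\beta_0)s$, where $\beta_1$ is the layered braid on the active strands, and the shuffles $s,s'$ pull the active strands to the left in front of the rest. The strands at $u$ are consecutive and move as a block under $s$. The same holds for the strands at $d$ under $s'$. By naturality of the braiding,
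\[
d\beta u=\gamma'\,(O\otimes\beta_0)\,\gamma,
\]
where $O$ is an overlap and $\gamma,\gamma'$ are braids on the source and the target of the peak. These two lists are $\prec\bn$, so (R4) proves the claim.

Suppose that no strand joins $u$ to $d$. Put the strands at $u$ first, then those at $d$, and then the rest. In the same way we get $d\beta u=\gamma'(\beta_1u\otimes d\beta_2\otimes\beta_0)\gamma$. Performing $d\beta_2$ before $\beta_1u$ exhibits this as a valley, which again proves the claim.

A diagram that is not a valley contains a peak. Rewriting that peak replaces one level by finitely many smaller ones. The finite multisets in a well-ordered set are well-ordered, so the lemma follows by induction on the multiset of levels.
\end{proof}

\begin{theorem}\label{thm:web}
The functor $\Ev:\Web\to\cD_\Lambda$ is fully faithful. In particular, the full subcategory of $\cD_\Lambda$ on the modules $L(\ba)$ is a finitely presented braided monoidal category.
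\end{theorem}

\begin{proof}
Fullness is Corollary~\ref{cor:valley}. Let $\bs,\bs'$ be standard lists and $w:\bs\to\bs'$ a valley. If $w$ has a descending vertex, then its first vertex is descending and starts from a standard list. This vertex strictly lowers the weight, so $we_\bs=0$ by Lemma~\ref{lem:e}(1) and (2). Similarly $e_{\bs'}w=0$ if $w$ has an ascending vertex.

By Lemmas~\ref{lem:peak} and \ref{lem:e}(2), the space $e_{\bs'}\Web(\bs,\bs')e_\bs$ is therefore zero or spanned by a single element $\beta e_\bs$, whose value is nonzero. So $\Ev$ is injective on this space.

Now let $\phi$ be any morphism with $\Ev(\phi)=0$. By Lemma~\ref{lem:e}(3), it is a linear combination of terms $g'(e_{\bs'}f'\phi\,ge_\bs)f$. Each bracket evaluates to zero, and hence is zero.
\end{proof}

\begin{remark}
For $\Lambda=P\times0$ every list is standard, so (R3) is empty and the basic lists are the pairs of fundamental weights. The braid of an overlap then has two or three strands. Thus in every type the category of fundamental modules is presented by relations indexed by pairs and triples of fundamental weights. For $\mathfrak{sl}_2$, the vertices are the cup and the cap, (R2) is the Kauffman bracket relation, and (R4) contains the loop value and the zigzag identities.
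\end{remark}

\section{The fundamental theorems}\label{sec:main}

\subsection{Main result}
Recall that $\fg$ is any simple Lie algebra, that $q$ is not a root of unity, and that $V=L(\lambda)$ is any nontrivial simple module.

\begin{theorem}\label{thm:main}
Let $\cF:\Tan\to\cD$ be the Reshetikhin--Turaev functor of $V$.
\begin{enumerate}
\item For all words $X,X'$ of the same degree,
\[
\cF\big(\Tan(X,X')\big)=\Hom_\U(X,X')^\Sigma .
\]
\item The kernel $\cI$ of $\cF$ is a finitely generated tensor ideal of $\Tan$.
\end{enumerate}
\end{theorem}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Tangle operators commute with $\U$ and $\Sigma$. Conversely, let $\phi\in\Hom_\U(X,X')^\Sigma$. Choose $\mu\in Q\cap P^+$ for which both Corollary~\ref{cor:proj} and Proposition~\ref{prop:full} hold, and a word $Y$ containing $L(\mu)$ (Lemma~\ref{lem:occur}). Let $e$ be the projection of $Y$ given by Corollary~\ref{cor:proj}. Let $f$ be an annular operator with $f_{L(\mu)}=\phi\otimes1$.

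By naturality, the tangle operator $f_Y(1\otimes e)$ agrees with $\phi\otimes e$ on the tensor product of $X$ with the $L(\mu)$-isotypic component of $Y$. Both maps commute with $\Sigma$, so they are equal. Taking the partial quantum trace over $Y$, we see that $\dim_q(eY)\,\phi$ is a tangle operator. The scalar $\dim_q(eY)$ is a positive integer multiple of $d_\mu$, and hence is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
For a tensor ideal $I\subseteq\cI$, let $\cB_I$ be the idempotent completion of $\Tan/I$. Finitely many morphisms of $\Tan/\cI$ can be lifted to $\Tan$. Any finitely many equations between them then hold modulo a finitely generated ideal $I\subseteq\cI$. We use this observation to enlarge such an ideal $I$ finitely many times, and show that the result is $\cI$.

{\bf Step 1: removing $\Sigma$.} Choose $\mu\in Q\cap P^+$ with trivial stabiliser in $\Sigma$, and a copy of $L(\mu)$ in a word $Y$ of degree $0$. Its translates under $\Sigma$ are pairwise non-isomorphic, and their sum $M$ is a $\U\rtimes\Sigma$-summand of $Y$. The $\U$-invariants of $M\otimes M^*$ form the regular representation of $\Sigma$.

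Let $A$ be the algebra of functions on $\Sigma$, with trivial action of $\U$. We have just realised $A$ as a $\U\rtimes\Sigma$-summand of a word of degree $0$. By part (1), the corresponding idempotent is a tangle operator. So are the multiplication of $A$, its unit, and the averaging map, which is a left inverse of the unit. The algebra $A$ is commutative, and its double braidings with $V$ and $V^*$ are trivial. These are finitely many data and equations, so we may lift them to $\cB_I$ for some finitely generated $I$.

Let $\cB_I^A$ be the category of free $A$-modules on words, with
\[
\cB_I^A(X,X')=\cB_I(X,X'\otimes A).
\]
It is braided monoidal because $A$ is commutative and transparent. The braided monoidal functor $\iota:\Tan\to\cB_I^A$ induced by the unit has kernel exactly $I$, because the unit has a left inverse.

For $I=\cI$ and words of equal degree, part (1) gives
\[
\cB_\cI^A(X,X')=\Hom_\U(X,X'\otimes A)^\Sigma\cong\Hom_\U(X,X').
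\]
The isomorphism is evaluation at $1\in\Sigma$. This is an algebra map $A\to\K$, so the isomorphism respects composition, tensor product and braiding. Put
\[
\Lambda=\{(\mu,d)\in P\times\Z\mid\mu-d\lambda\in Q\}.
\]
We have identified $\cB_\cI^A$ with the full subcategory of $\cD_\Lambda$ on the words, graded by their degree. By Lemma~\ref{lem:occur}, its idempotent completion contains every simple object of $\cD_\Lambda$.

{\bf Step 2: lifting the presentation.} Choose the set $\Omega$ of Section~\ref{sec:web} to contain the highest weights of $V$ and $V^*$, in degrees $1$ and $-1$. Realise each $L(a)$, $a\in\Omega$, by an idempotent on a word, using the identity maps of $V$ and $V^*$ for these two. After enlarging $I$, we can lift these idempotents and all the vertices to $\cB_I^A$ in such a way that the finitely many relations (R1)--(R4) hold. This defines a braided monoidal functor $\Psi$ from $\Web$ to the idempotent completion of $\cB_I^A$, whose reduction modulo $\cI$ is $\Ev$.

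By Theorem~\ref{thm:web}, we have $\cF=\Ev\circ\tilde\cF$ for a monoidal functor $\tilde\cF:\Tan\to\Web$ with kernel $\cI$. The monoidal functors $\Psi\tilde\cF$ and $\iota$ agree on objects. They agree modulo $\cI$ on the finitely many crossings, cups and caps that generate $\Tan$. After one more enlargement of $I$ they agree on these generators, and so $\Psi\tilde\cF=\iota$. Therefore
\[
\cI=\ker\tilde\cF\subseteq\ker\iota=I .\qedhere
\]
\end{proof}

\subsection{Consequences}
By a \emph{skein relation} we mean a linear combination of tangles with common boundary. A link invariant \emph{satisfies} it if the corresponding combination of values vanishes however the tangles are completed to links outside a ball.

\begin{corollary}\label{cor:skein}
There are finitely many skein relations such that $J_V$ is the only $\K$-valued invariant of framed oriented links that satisfies them and takes the value $1$ on the empty link. The skein relations satisfied by $J_V$ are exactly the elements of $\cI$, so they are all consequences of these finitely many.
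\end{corollary}

\begin{proof}
Take a finite set of generators of $\cI$. For each link $L$, the element $L-J_V(L)\,\varnothing$ lies in $\cI$, which gives the first assertion.

For the second, the pairing $(\phi,\psi)\mapsto\Tr_q(\psi\phi)$ between $\Hom_\U(X,X')$ and $\Hom_\U(X',X)$ is nondegenerate, since all $d_\mu\neq0$. It is $\Sigma$-invariant, so it remains nondegenerate on $\Sigma$-invariants. By Theorem~\ref{thm:main}(1), if $\cF(\tau)\neq0$, then $J_V$ is nonzero on the closure of $\tau'\tau$ for some tangle $\tau'$.
\end{proof}

We now return to the centre. For a word $Y$ and a tangle $\tau:Y\to Y$, define
\[
C_\tau=\Tr_1\big((K_{2\rho}\,\cF(\tau)\otimes1)\,\Gamma_Y\big).
\]
These are the central elements obtained by encircling a strand with an arbitrary link coloured by $V$. Their span contains the $C_{V,\ell}$. Put $z_\mu=\Tr_1((K_{2\rho}\otimes1)\Gamma_{L(\mu)})$. The Harish-Chandra image of $z_\mu$ is the character of $L(\mu)$, and the $z_\mu$ form a basis of the centre; see, e.g., \cite{Bau98}.

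\begin{corollary}\label{cor:centre}
The $C_\tau$ have the same span as the sums $\sum_{\sigma\in\Sigma}z_{\sigma\mu}$ with $\mu\in P^+\cap(Q+\Z\lambda)$. Hence they span the centre of $\U$ if and only if $\lambda$ generates $P/Q$ and $\Sigma$ is trivial.
\end{corollary}

\begin{proof}
We have $C_\tau=\sum_\mu t_\mu z_\mu$, where $t_\mu$ is the trace of $\cF(\tau)$ on $\Hom_\U(L(\mu),Y)$. The coefficient $t_\mu$ is constant on $\Sigma$-orbits, and vanishes unless $\mu\in Q+\Z\lambda$. Conversely, let $Y$ contain $L(\mu)$, as in Lemma~\ref{lem:occur}. By Theorem~\ref{thm:main}(1), the projection onto the isotypic components of types $\sigma\mu$ is a tangle operator. It yields a nonzero multiple of $\sum_\sigma z_{\sigma\mu}$.
\end{proof}

For the natural modules of types $\mathsf B$ and $\mathsf D$, the weight $\lambda$ does not generate $P/Q$. So no link coloured by $V$ can replace the spin and half-spin generators of \cite{DZ25}.

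Let $N$ be a connected oriented $3$-manifold, and let $\mathrm{Sk}(N)$ be its skein module for the ribbon category of modules with weights in $Q+\Z\lambda$; see \cite{GJS23}. It is spanned by coloured ribbon graphs, and $\Sigma$ acts on it by twisting the colours.

\begin{corollary}\label{cor:3mfd}
The space $\mathrm{Sk}(N)^\Sigma$ is spanned by links coloured by $V$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:occur}, we may assume that every edge of a ribbon graph is coloured by $V$. We may also merge all its coupons into a single one, labelled by an invariant vector $\phi$ in a word $X$. Each edge meeting this coupon has both ends on it, so $X$ has degree $0$. Averaging over $\Sigma$ replaces $\phi$ by a $\Sigma$-invariant vector. By Theorem~\ref{thm:main}(1), this vector is a linear combination of tangles.
\end{proof}

Morton and Cromwell \cite{MC96} showed that $J_V$ cannot distinguish mutant knots when $V\otimes V$ is multiplicity free. For links we obtain a statement in the opposite direction. When $\Sigma$ is trivial, its hypothesis says exactly that $V\otimes V$ is not multiplicity free.

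\begin{corollary}\label{cor:mut}
If $\End_\U(V\otimes V)^\Sigma$ is not commutative, then $J_V$ distinguishes some pair of mutant links.
\end{corollary}

\begin{proof}
For a tangle $\tau:V\otimes V\to V\otimes V$, let $\bar\tau$ be obtained by rotating $\tau$ through $\pi$ about the horizontal axis and reversing all its orientations. This operation reverses the order of composition. The closures of $\tau'\tau$ and $\tau'\bar\tau$ are mutants. If $J_V$ never distinguishes them, then $\cF(\bar\tau)=\cF(\tau)$ for all $\tau$, by Corollary~\ref{cor:skein}. The tangle operators on $V\otimes V$ then commute with each other, contradicting Theorem~\ref{thm:main}(1).
\end{proof}

We end with a remark on what these results leave open.

\begin{remark}
The coefficients in (R2)--(R4) are determined by finitely many problems of linear algebra, but we have not computed them in closed form. Nor have we bounded the number of strands needed in Corollary~\ref{cor:skein}. Corollary~\ref{cor:centre} concerns all the elements $C_\tau$, and does not assert that the $C_{V,\ell}$ alone generate their span. Finally, the proofs rely on semisimplicity and on the nonvanishing of quantum dimensions, so they do not cover roots of unity or quantum supergroups.
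\end{remark}

\end{document}
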